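\documentclass{amsart}
\usepackage[T5,T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rem}[thm]{Remark}

\newcommand{\AC}{\mathsf{AC}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\NL}{\mathsf{NL}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tw}{\tilde w}
\newcommand{\Nguyen}{{\fontencoding{T5}\selectfont Nguyễn}}

\begin{document}

\title[Alternating cycles by repeated squaring]{Alternating cycles by repeated
squaring: weighted perfect matchings, negative cycles and proof nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that testing whether a given perfect matching of a general graph has
minimum weight is in $\AC^1$, for arbitrary integer weights written in binary.
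Within the same bound we compute a minimum mean alternating cycle and, if the
matching is optimal, all shortest alternating paths and an optimal dual solution.
To our knowledge, no circuits of polylogarithmic depth and polynomial size were
known for these tasks, even with randomness.

It follows that negative cycles and shortest paths in undirected graphs with
negative weights can be found in $\AC^1$, that shortest odd paths can, and that
optimality can be tested in $\AC^1$ for every integer program of Edmonds--Johnson
type. We also sequentialize MLL+Mix proof nets in $\AC^1$.

The algorithm is a form of repeated squaring that never handles blossoms. These
enter only in its analysis, where they draw an outerplanar graph on the cycle
being sought.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{From uniqueness to optimality}

Building on work of Retoré, \Nguyen~\cite{Ngu20} showed that recognizing the proof
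nets of multiplicative linear logic with Mix (the problem \textsc{MixCorr}) is
equivalent to deciding whether a given perfect matching is the only one (the
problem \textsc{UniquenessPM}). He also tied the parallel complexity of both
problems to a conjecture attributed to Lovász. Uniqueness is a special case of a
more basic question of matching theory.

\begin{prob}[\textsc{OptimalityPM}]
Given a graph $G$, integer edge weights in binary and a perfect matching $M$, does
$M$ have minimum weight among the perfect matchings of $G$?
\end{prob}

Indeed, $M$ is unique exactly when it is optimal for the weights $0$ on $M$ and
$-1$ elsewhere. For bipartite graphs, \textsc{OptimalityPM} asks whether a
directed graph has a negative cycle. The textbook answer is to square a matrix
$O(\log n)$ times in the $(\min,+)$ semiring, which takes logarithmic depth however
large the weights are. For general graphs, \textsc{OptimalityPM} contains the
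undirected version of that question, and a closely related computation gives
shortest paths.

\begin{prob}[\textsc{UndirectedSP}]
Given an undirected graph with integer edge weights in binary, possibly negative,
find a cycle of negative weight or, if there is none, a shortest path between
every two connected vertices.
\end{prob}

Our goal is to bring the general case down to the depth of the bipartite one.

\subsection{Bipartite vs general graphs}

Repeated squaring relies on two properties of directed graphs: subpaths of
shortest paths are shortest, and a walk can always be shortened to a path. Both
fail here. Take a triangle with $w(sa)=w(st)=1$ and $w(at)=-1$. It has no negative
cycle, and the shortest path from $s$ to $t$ goes through $a$. Yet the edge $sa$
is not a shortest path, and the walk $s,t,a,t$ is shorter than every path from $s$
to $t$.

The known polynomial-time algorithms therefore go through Edmonds's
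blossoms~\cite{Edm65}, or through algebra. See~\cite{Seb90,GS21} for undirected
shortest paths, \cite{BK09} for minimum mean cycles, and~\cite{GKT01,Bab06} for
linear-time algorithms in the unweighted acyclic case. \textsc{OptimalityPM} also
has a compact linear programming formulation~\cite{VE03}. None of these gives
polylogarithmic depth for binary weights.

The parallel algorithms for matching are algebraic. With weights in \emph{unary},
a minimum weight perfect matching can be found in randomized $\NC$~\cite{MVV87}
and in $\mathsf{quasiNC}$~\cite{ST17}. In bipartite graphs it can be found in
$\NC$, by the recent theorem of Chatterjee, Ghosh, Gurjar, Raj and
Thierauf~\cite{CGG26} (see also~\cite{KS26}). The size of all these circuits
depends polynomially on the weights themselves, so it is exponential for binary
weights. Scaling does not help, as it treats the bits one after the other.

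\subsection{Contributions}

\subsubsection{The main theorem}

The \emph{cost} of an alternating cycle $C$ for $M$ is
$w(C\setminus M)-w(C\cap M)$, and its \emph{mean} is its cost divided by its
length.

\begin{thm}\label{thm:main}
Given a graph $G$, integer edge weights $w$ in binary and a perfect matching $M$,
the following can be computed in $\AC^1$.
\begin{enumerate}
\item[(i)] An alternating cycle of minimum mean, if there is an alternating cycle.
In particular, \textsc{OptimalityPM} is in $\AC^1\subseteq\NC^2$.
\item[(ii)] If $M$ is optimal: for all vertices $u\ne v$, a minimum weight perfect
matching of $G-u-v$, or the fact that there is none.
\item[(iii)] If $M$ is optimal: an optimal dual solution for Edmonds's linear
program, with laminar support.
\end{enumerate}
\end{thm}

The algorithm for (i) and (ii), in Section~\ref{sec:squaring}, keeps a table of
partial solutions indexed by sets of at most eight vertices. In each round it
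tries all ways of gluing a few of them. The point is to prove that the lightest
entries fit together. We do so by showing that the blossoms of an optimal dual
solution define an outerplanar graph on the optimal cycle. Every part of the cycle
with few neighbors in that graph is the optimal solution of one table cell.

Laminar duals also drive the analysis in~\cite{ST17}, and our way of splitting a
tree into pieces with small boundary is classical~\cite{Bre74,Bod89}. The
description of blossoms that yields (iii) from (ii), in Section~\ref{sec:dual}, is
due to Cygan, Gabow and Sankowski~\cite{CGS15}.

\subsubsection{Applications}

In Section~\ref{sec:applications} we deduce that \textsc{UndirectedSP} and the
shortest odd path problem are in $\AC^1$. So is testing the optimality of a
solution to an integer program whose columns have $\ell_1$-norm at most $2$. This
is the class of Edmonds and Johnson~\cite{EJ70}, which includes minimum cost
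flows, $b$-matchings and $T$-joins. \emph{Finding} an optimal solution to such a
program is $\mathsf P$-hard~\cite{GSS82}.

In Section~\ref{sec:nets} we return to proof nets. A well-chosen weight function
gives a sequentialization by sorting, which solves the problem \textsc{MixSeq}
of~\cite{Ngu20} in $\AC^1$. The unweighted uniqueness test, and with it Lovász's
conjecture, is a special case of (i).

All our algorithms start from a given solution. We do not prove that a perfect
matching of a general graph can be \emph{found} in $\NC$.

\section{Preliminaries}

\subsection{Terminology}

\subsubsection{Graph theory}

Graphs are undirected and loopless, and may have parallel edges. Paths and cycles
do not repeat vertices. We write $G=(V,E)$ and $n=|V|$. For $X\subseteq E$, the
set of endpoints of edges of $X$ is $V(X)$. For $L\subseteq V$, the set of edges
with exactly one endpoint in $L$ is $\delta(L)$. A family of sets is
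\emph{laminar} if any two members are nested or disjoint.

Given a perfect matching $M$, a cycle is \emph{alternating} if every second edge
belongs to $M$. The perfect matchings of $G$ are the symmetric differences of $M$
with vertex-disjoint unions of alternating cycles. Thus $M$ is optimal if and only
if no alternating cycle has negative cost.

\subsubsection{Complexity classes}

$\AC^k$ is the class of functions computed by logspace-uniform circuits of
unbounded fan-in, polynomial size and depth $O(\log^k N)$ on inputs of length $N$.
Adding or comparing two integers is in $\AC^0$. Hence so is selecting the least of
polynomially many integers. Multiplication, iterated addition, sorting and graph
reachability are in $\AC^1$. This class is closed under composition and under
polynomially many parallel calls, and $\NL\subseteq\AC^1\subseteq\NC^2$.

\subsection{Dual solutions}

Let $c$ be a real weight function on the edges. A \emph{dual solution} consists of
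numbers $(y_v)_{v\in V}$, a laminar family $\cL$ of vertex sets of odd size (the
\emph{blossoms}), and numbers $z_L>0$ for $L\in\cL$. We require that every edge
$e=uv$ has nonnegative \emph{slack}
\[
 \sigma(e)=c(e)-y_u-y_v-\sum_{L\in\cL:\;e\in\delta(L)}z_L .
\]
An edge of slack $0$ is \emph{tight}.

\begin{thm}[Edmonds~\cite{Edm65}; see {\cite[Chapters 25--26]{Sch03}}]\label{thm:edmonds}
If $G$ has a perfect matching, then there is a dual solution for which
$\sum_v y_v+\sum_L z_L$ equals the minimum weight of a perfect matching.
\end{thm}

Such a dual solution is called \emph{optimal}. We need complementary slackness in
a form that also covers induced subgraphs.

\begin{lem}\label{lem:slack}
Fix a dual solution for $G$ and a set $F\subseteq V$. Let $P$ be a perfect
matching of $G-F$ whose edges are tight, with $|P\cap\delta(L)|\le1$ for all
$L\in\cL$. Then $P$ has minimum weight among the perfect matchings of $G-F$.

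Conversely, if the dual solution is optimal, then every minimum weight perfect
matching of $G$ consists of tight edges and has exactly one edge in each
$\delta(L)$.
\end{lem}

\begin{proof}
Every perfect matching $Q$ of $G-F$ satisfies
\[
 c(Q)=\sum_{v\notin F}y_v+\sum_{L\in\cL}z_L\,|Q\cap\delta(L)|+\sum_{e\in Q}\sigma(e),
 \qquad |Q\cap\delta(L)|\equiv|L\setminus F|\pmod 2 .
\]
The matching $P$ minimizes each term on the right. For the converse take
$F=\emptyset$, so that each $|Q\cap\delta(L)|$ is odd.
\end{proof}

\section{Repeated squaring for general graphs}\label{sec:squaring}

This section proves parts (i) and (ii) of Theorem~\ref{thm:main}.

\subsection{Fragments}\label{sec:fragments}

We first normalize the weights. Let $\mu(v)$ be the weight of the edge of $M$ at
$v$, and replace each weight $w(uv)$ by $2w(uv)-\mu(u)-\mu(v)$. This doubles the
cost of every alternating cycle. For each $F$, it preserves the order of the
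weights of the perfect matchings of $G-F$. So we may assume that \emph{$w$ vanishes
on $M$}.

Next we break ties. Number the edges outside $M$ from $1$ to $m$, and give the
$i$-th one the weight
\[
 \tw(e)=n^2\,2^m\,w(e)+2^{i-1}.
\]
Set $\tw=0$ on $M$. These weights have polynomially many bits. Distinct subsets of
$E\setminus M$ have distinct $\tw$-weights, as one sees modulo $2^m$. For nonempty
sets of at most $n$ edges, a strict inequality between two values of $w(X)$, or of
$w(X)/|X|$, remains true for $\tw$. Indeed, two distinct ratios differ by at least
$1/n^2$. Finally, if $M$ is optimal for $w$, then every alternating cycle has
positive cost for $\tw$. It therefore suffices to prove (i) and (ii) for $\tw$.

\begin{defi}
A \emph{fragment} is a matching $X\subseteq E\setminus M$. It \emph{fits} a set
$F\subseteq V$ if $F\cap V(X)=\emptyset$ and $F\cup V(X)$ is a union of edges of
$M$. In that case its \emph{completion} is $X$ together with the edges of $M$
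disjoint from $F\cup V(X)$.
\end{defi}

Completion is a weight-preserving bijection from the fragments that fit $F$ to the
perfect matchings of $G-F$. Its inverse is $P\mapsto P\setminus M$. The fragments
that fit $\emptyset$ are the sets of non-matching edges of vertex-disjoint unions
of alternating cycles.

\subsection{The algorithm}

The algorithm maintains a table with one \emph{cell} $(F,k)$ for each
$F\subseteq V$ with $|F|\le8$ and each $0\le k\le n/2$. A cell either is vacant or
stores a fragment with $k$ edges that fits $F$. At first all cells are vacant. We
perform $\lceil2\log_2n\rceil+1$ rounds of the following two steps.
\begin{enumerate}
\item Consider every choice of at most three stored fragments and at most three
edges of $E\setminus M$. If the chosen objects are pairwise vertex-disjoint, call
their union a \emph{candidate}. The empty choice is allowed.
\item In each cell $(F,k)$, store the candidate of least $\tw$-weight among those
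with $k$ edges that fit $F$, if there is one.
\end{enumerate}

A stored fragment is itself a candidate, so the contents of a cell can only
improve. Call $X$ \emph{extremal for $F$} if it has least $\tw$-weight among
\emph{all} fragments with $|X|$ edges that fit $F$. Since there are no ties, such
a fragment enters the cell $(F,|X|)$ as soon as it is a candidate, and it stays
there.

\begin{lem}\label{lem:circuit}
The final table can be computed in $\AC^1$.
\end{lem}

\begin{proof}
Store each fragment as a bit vector, together with its weight. There are
polynomially many cells and polynomially many choices in step~(1). The weight and
the size of a candidate are sums of at most six known numbers. Disjointness and
fitting are conjunctions of conditions on single vertices and on edges of $M$.
Step~(2) selects a minimum. So each round is in $\AC^0$.
\end{proof}

\begin{rem}
Most cells never receive their extremal fragment. This is to be expected, since
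finding the lightest cycle of a graph with negative cycles is
$\mathsf{NP}$-hard. We only show that the cells needed for one particular cycle
are correct.
\end{rem}

\subsection{The outerplanar graph of a critical cycle}\label{sec:outerplanar}

Let $\Gamma$ be any graph with a perfect matching $M$, and let $c$ be a real weight
function that vanishes on $M$. An alternating cycle $C$ is \emph{critical} if $M$
and $M\triangle C$ both have minimum $c$-weight. Fix such a cycle, and list its
edges in order as
\[
 e_1,f_1,e_2,f_2,\dots,e_s,f_s,\qquad e_i\notin M,\quad f_i\in M .
\]
Indices are taken modulo $s$, so $e_i$ has one endpoint in $f_{i-1}$ and one in
$f_i$.

Fix an optimal dual solution for $c$. By Lemma~\ref{lem:slack}, all edges of
$M\cup C$ are tight, and each of $M$ and $M\triangle C$ has exactly one edge in
$\delta(L)$ for $L\in\cL$. If these two edges coincide, then $C$ avoids
$\delta(L)$. Otherwise,
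\begin{equation}\label{eq:cross}
 (M\cup C)\cap\delta(L)=\{e_i,f_j\}\quad\text{for some } i,j .
\end{equation}

\begin{defi}
The \emph{dependency polygon} $H$ is the graph on $\{1,\dots,s\}$ in which $i$ is
adjacent to $i+1$, and in which $i$ is adjacent to $j$ whenever \eqref{eq:cross}
holds for some $L\in\cL$. Loops are discarded. For $I\subseteq\{1,\dots,s\}$, let
$\partial I$ be the set of neighbors of $I$ in $H$ that lie outside $I$.
\end{defi}

\begin{lem}\label{lem:noncrossing}
Place $1,\dots,s$ in this order on a circle. Then no two edges of $H$ cross.
\end{lem}

\begin{proof}
Suppose that the chords $\{i,j\}$ and $\{i',j'\}$, coming from $L$ and $L'$,
cross. The four indices are then distinct and interleaved, so the pairs
$\{e_i,f_j\}$ and $\{e_{i'},f_{j'}\}$ are interleaved along $C$. Deleting these
four edges cuts $C$ into four nonempty paths. The cycle enters and leaves $L$ only
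at $e_i$ and $f_j$, and likewise for $L'$. So each of $L\cap L'$, $L\setminus L'$
and $L'\setminus L$ contains one of the paths. This contradicts laminarity.
\end{proof}

The next lemma replaces the optimality of subpaths. For
$I\subseteq\{1,\dots,s\}$, put
\[
 X_I=\{e_i: i\in I\},\qquad
 F_I=V\bigl(\{f_j: j\in I\cup\partial I\}\bigr)\setminus V(X_I).
\]

\begin{lem}\label{lem:pieces}
The fragment $X_I$ fits $F_I$, and $|F_I|=2|\partial I|$. Moreover, $X_I$ has
minimum $c$-weight among all fragments of $\Gamma$ that fit $F_I$.
\end{lem}

\begin{proof}
If $i\in I$, then $i-1\in I\cup\partial I$. So $V(X_I)$ is covered by the edges
$f_j$ with $j\in I\cup\partial I$. This shows that $X_I$ fits $F_I$, and that
$|F_I|=2|I\cup\partial I|-2|I|$. The completion of $X_I$ is
\[
 P=X_I\cup\bigl(M\setminus\{f_j: j\in I\cup\partial I\}\bigr).
\]
All its edges are tight. Let $L\in\cL$. If $C$ avoids $\delta(L)$, then
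$P\cap\delta(L)\subseteq M\cap\delta(L)$ has at most one element. Otherwise
\eqref{eq:cross} holds, and $j$ is equal or adjacent to $i$ in $H$. If $e_i\in P$,
then $i\in I$, so $j\in I\cup\partial I$ and $f_j\notin P$. Again
$|P\cap\delta(L)|\le1$, and Lemma~\ref{lem:slack} applies.
\end{proof}

\subsection{A balanced decomposition}

We measure the height of a rooted tree by the number of nodes on a longest branch.

\begin{lem}\label{lem:balanced}
There is a rooted tree of height at most $2\log_2s+2$, with nodes labeled by
subsets of $\{1,\dots,s-1\}$, such that:
\begin{itemize}
\item the root is labeled by $\{1,\dots,s-1\}$;
\item every label $I$ satisfies $|\partial I|\le4$;
\item every label is the disjoint union of the labels of at most three children
and of at most three further points.
\end{itemize}
\end{lem}

\begin{proof}
For $s\le4$ a single node suffices. Otherwise, use Lemma~\ref{lem:noncrossing} to
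extend $H$ to a triangulation of the $s$-gon. Let $T$ be the dual tree, whose nodes
are the triangles and whose edges correspond to the diagonals. It has maximum
degree at most three. The triangles containing a given point form a path in $T$,
and consecutive ones share a diagonal ending at that point.

A \emph{region} is a subtree $R$ of $T$ with at most two edges of $T$ leaving it.
Let $I(R)$ be the set of points all of whose triangles lie in $R$. A point of
$\partial I(R)$ has a triangle in $R$ and a triangle outside $R$. It is therefore
an endpoint of a diagonal leaving $R$, and so $|\partial I(R)|\le4$.

Removing a triangle $\Delta$ from $R$ leaves at most three subtrees, which we call
the \emph{parts}. The triangles of a point of $I(R)\setminus\Delta$ all lie in one
part. Hence $I(R)$ is the disjoint union of a subset of $\Delta$ and of the sets
$I(R')$ for the parts $R'$.

We choose $\Delta$ as follows. Let $g$ be a centroid of $R$, so that the components
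of $R-g$ have at most $|R|/2$ nodes.
\begin{itemize}
\item If at most one edge leaves $R$, take $\Delta=g$. Each part is a region of
size at most $|R|/2$.
\item If two edges leave $R$, at nodes $p$ and $q$, let $\Delta$ be the node
nearest to $g$ on the path from $p$ to $q$. No part contains both $p$ and $q$, so
each part is a region. A part containing $p$ or $q$ avoids $g$, so it has size at
most $|R|/2$. Any other part has only one leaving edge.
\end{itemize}
Recursing on the parts at least halves the size every two steps. A region $R$ thus
yields a tree of height at most $2\log_2|R|+1$.

Finally, remove from $T$ a triangle containing the point $s$. The parts are
regions, and their sets $I(R')$ avoid $s$. Attach their trees to a root labeled by
$\{1,\dots,s-1\}$, whose only neighbor is $s$.
\end{proof}

\subsection{Correctness of the algorithm}

\begin{prop}\label{prop:found}
Let $\Gamma$ be $G$, possibly with one additional non-matching edge. Let $c$ be a
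weight function on $\Gamma$ that vanishes on $M$ and equals $\tw-\lambda$ on
$E\setminus M$, for some real constant $\lambda$. Let $C$ be a critical cycle, and
let $e=uv\in C\setminus M$ be such that $C-e$ lies in $G$. Put
$X=C\setminus(M\cup\{e\})$. After $\lceil2\log_2n\rceil$ rounds of the algorithm on
$G$, the cell $(\{u,v\},|X|)$ stores $X$.
\end{prop}

\begin{proof}
Number the edges of $C$ so that $e=e_s$. If $s=1$, then $X$ is empty, it fits
$\{u,v\}$, and it is stored in the first round. So let $s\ge2$, and let $I$ be a
label of the tree in Lemma~\ref{lem:balanced}.

Since $s\notin I$, the fragment $X_I$ lies in $G$. On the fragments of $G$ with
$|I|$ edges, $c$ and $\tw$ differ by the constant $\lambda|I|$. By
Lemma~\ref{lem:pieces}, $X_I$ is therefore extremal for $F_I$, and $|F_I|\le8$.

We claim that if the subtree at $I$ has height $h$, then $X_I$ is stored in
$(F_I,|I|)$ from round $h$ on. By induction, the fragments of the children are
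stored after round $h-1$. The fragment $X_I$ is their union with at most three
edges. These objects are pairwise vertex-disjoint, being disjoint subsets of the
matching $C\setminus M$. So $X_I$ is a candidate in round $h$, which proves the
claim.

At the root, $X_I=X$ and $F_I=\{u,v\}$. The height is at most
$2\log_2s+2\le2\log_2n$, because $s\le n/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(i)]
If there is no alternating cycle, all cells $(\emptyset,k)$ with $k\ge1$ stay
vacant. Otherwise, let $\lambda$ be the minimum of $\tw(Y)/|Y|$ over the nonempty
fragments $Y$ that fit $\emptyset$. A minimizer of smallest size comes from a
single alternating cycle, since otherwise one of its cycles would be a smaller
minimizer. Let $Y=C\setminus M$ be such a minimizer.

Put $c=\tw-\lambda$ on $E\setminus M$ and $c=0$ on $M$. Every perfect matching has
nonnegative $c$-weight, and $M$ and $M\triangle C$ have $c$-weight $0$. So $C$ is
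critical. By Proposition~\ref{prop:found}, applied to any $e\in Y$, the fragment
$Y$ is a candidate in the last round.

Among the fragments stored in the cells $(\emptyset,k)$ with $k\ge1$, we therefore
select one of least ratio $\tw/k$, taking $k$ as small as possible. It is a
minimizer of smallest size, so it gives an alternating cycle of minimum mean.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(ii)]
If $G-u-v$ has no perfect matching, all cells $(\{u,v\},k)$ stay vacant. Otherwise
let $P$ be its $\tw$-lightest perfect matching. The set $M\triangle P$ contains no
cycle: such a cycle would have positive cost, and switching $P$ along it would
make $P$ lighter. So $M\triangle P$ is a path from $u$ to $v$.

Add a new edge $e=uv$. Let $c(e)=-\tw(P)$, and let $c=\tw$ on $E$. Every perfect
matching of the enlarged graph has nonnegative $c$-weight, and $M$ and
$P\cup\{e\}$ have $c$-weight $0$. So $(M\triangle P)\cup\{e\}$ is a critical
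cycle. By Proposition~\ref{prop:found} with $\lambda=0$, the fragment
$P\setminus M$ is stored in one of the cells $(\{u,v\},k)$. We output the
completion of the lightest fragment in these cells.
\end{proof}

\begin{rem}
The number $\lambda$, the extra edge and the dual solution occur only in the
proofs. One run of the algorithm serves for (i) and for all pairs $u,v$ in (ii).
The table has $O(n^9)$ cells, and we have made no attempt to reduce the size of
the circuit.
\end{rem}

\section{Recovering the blossoms}\label{sec:dual}

We now prove Theorem~\ref{thm:main}\,(iii). Assume that $M$ is optimal and that
$w$ vanishes on $M$. This is no restriction: a dual solution $(y,z)$ for the
normalized weights of Section~\ref{sec:fragments} gives the dual solution
$((y+\mu)/2,\,z/2)$ for the original ones.

Let $G^+$ be $G$ with a new vertex $r$, joined to every vertex by an edge of weight
$0$. Write $V^+=V\cup\{r\}$. For $v\in V^+$ and for an edge $e=uv$ of $G^+$, define
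\begin{align*}
 \varphi(v)&=\min\{w(P): P\text{ a perfect matching of }G^+-v\},\\
 t(e)&=w(e)+\varphi(u)+\varphi(v).
\end{align*}
We have $\varphi(r)=0$. For $v\in V$, the value $\varphi(v)$ is the least weight of
a perfect matching of some $G-u-v$. It is finite, since $u$ can be the mate of $v$.
So $\varphi$ and $t$ are computable in $\AC^1$ by part~(ii).

The following description of the blossoms comes from~\cite{CGS15}. We include a
proof because Section~\ref{sec:nets} uses its details.

\begin{prop}\label{prop:dual}
Let $\cL^+$ be the family of all connected components, with more than one vertex,
of the graphs $(V^+,\{e:t(e)\le\theta\})$ for $\theta\in\mathbb R$. Let $\tau(L)$
be the least $\theta$ for which $L$ is such a component. Write $L_e$ and $L_v$ for
the smallest members of $\cL^+$ containing the edge $e$ and the vertex $v$, and
$L^\uparrow$ for the smallest member strictly containing $L$. Then:
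\begin{enumerate}
\item[(a)] $t(e)\ge\tau(L_e)$ for every edge $e$, with equality if $e\in M$;
\item[(b)] for $v\in L\in\cL^+$, every minimum weight perfect matching of $G^+-v$
contains a perfect matching of $G^+[L]-v$;
\item[(c)] for $L\in\cL^+$, the matching $M$ has no edge in $\delta(L)$ if
$r\in L$, and exactly one otherwise;
\item[(d)] the values $y_v=\tau(L_v)/2-\varphi(v)$ for $v\in V$, and
$z_L=(\tau(L^\uparrow)-\tau(L))/2$ for the sets $L\in\cL^+$ avoiding $r$, form an
optimal dual solution for $G$.
\end{enumerate}
\end{prop}

\begin{proof}
Add another vertex $r^*$, joined to each $v\in V^+$ by an edge of weight
$-\varphi(v)$. In the resulting graph the minimum weight of a perfect matching is
$0$, and every edge $r^*v$ lies in an optimal one. Take an optimal dual solution
$(y,\cL,z)$ for this graph. Replacing the sets that contain $r^*$ by their
complements keeps the family laminar. The values $z_L$ of singletons and of $V^+$
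can be moved into $y$. So we may assume that $\cL$ consists of proper subsets of
$V^+$ of size at least three.

For the moment, define $\cL^+=\cL\cup\{V^+\}$ and
\[
 \tau(L)=-2y_{r^*}-2\sum_{L'\in\cL:\;L'\supseteq L}z_{L'} .
\]
We will check that these agree with the objects in the statement. The function
$\tau$ is strictly increasing under inclusion. Tightness of $r^*v$ gives
$y_v=\tau(L_v)/2-\varphi(v)$. Substituting this in the definition of the slack
gives, for every edge $e$ of $G^+$,
\[
 t(e)=\tau(L_e)+\sigma(e).
\]

An optimal perfect matching containing $r^*v$, with $v\in L$, has no other edge in
$\delta(L)$. It therefore matches $L-v$ by tight edges, which proves (b). Since
this holds for all $v\in L$, the tight edges inside $L$ connect $L$. Otherwise
they would have an odd component, and we could take $v$ outside it. These edges
satisfy $t\le\tau(L)$. Conversely, every edge with $t(e)\le\theta$ lies inside the
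set $L_e$, and $\tau(L_e)\le\theta$.

Thus the nontrivial components of $\{e:t(e)\le\theta\}$ are the maximal sets
$L\in\cL^+$ with $\tau(L)\le\theta$. This identifies $\cL^+$ and $\tau$ with the
objects in the statement, and gives the formulas for $y$ and $z$.

The matching $M\cup\{rr^*\}$ is optimal, so Lemma~\ref{lem:slack} gives (a) and
(c). Now delete $r$, $r^*$ and the sets containing $r$. Slacks can only grow. By
(c), the edges of $M$ stay tight, and $M$ has exactly one edge in $\delta(L)$ for
each remaining $L$. The value of the remaining dual solution is therefore $w(M)$,
which proves (d).
\end{proof}

Only the thresholds $\theta=t(e)$ need to be examined, and each takes one
connectivity computation. This completes the proof of Theorem~\ref{thm:main}.

\section{Applications in combinatorial optimization}\label{sec:applications}

The reductions to matching in this section are classical (see~\cite{Sch03}). We
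spell them out to check that each comes with the required initial matching.

\subsection{Updating an optimal matching}

\begin{cor}\label{cor:update}
Given a minimum weight perfect matching $M$ of $G$, one can compute in $\AC^1$:
\begin{enumerate}
\item[(a)] the set of edges that lie in some minimum weight perfect matching;
\item[(b)] a lightest perfect matching other than $M$;
\item[(c)] a minimum weight perfect matching after an arbitrary change to the
edges and weights at one vertex;
\item[(d)] a minimum weight perfect matching of $G-F$, for any $F$ of bounded size.
\end{enumerate}
In \emph{(b)--(d)}, the algorithm also detects when no such matching exists.
\end{cor}

\begin{proof}
Theorem~\ref{thm:main}\,(ii) gives the lightest perfect matching through each
edge. This yields (a) and (b). It also yields (c), because a change at $u$ does not
affect the graphs $G-u-v$.

For (d), pick $u\in F$. If $G-F$ has a perfect matching $P$, then $M\triangle P$
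contains a path from $u$ to some $v\in F$, so $G-u-v$ has a perfect matching. Find
any $v\in F$ with the latter property, and continue with $G-u-v$, its optimal
matching, and $F\setminus\{u,v\}$. If there is no such $v$, report failure.
\end{proof}

\subsection{Paths and cycles in undirected graphs}

\begin{cor}
\textsc{UndirectedSP} is in $\AC^1$. So is finding a minimum mean cycle in an
undirected graph with binary weights.
\end{cor}

\begin{proof}
For each edge $e=uv$, create two vertices $(e,u)$ and $(e,v)$, joined by a
matching edge of weight $-w(e)$. For each vertex $v$, create $v^\circ$ and $v^*$,
joined by a matching edge of weight $0$. Make $v^\circ$ and the vertices $(e,v)$
into a clique of non-matching edges of weight $0$.

Let $T$ be a set of original vertices, and delete $v^*$ for each $v\in T$. To a
perfect matching of what remains, associate the set $J$ of original edges whose
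matching edge it omits. The sets obtained are exactly those with odd degree on $T$
and even degree elsewhere. The weight of the matching is $w(J)-w(E)$.

For $T=\emptyset$, the sets $J$ are the edge-disjoint unions of cycles, and the
given matching corresponds to $J=\emptyset$. Theorem~\ref{thm:main}\,(i) finds a
nonempty $J$ of minimum mean weight. Every cycle inside $J$ has that same mean,
because removing it leaves an edge-disjoint union of cycles. This gives a minimum
mean cycle, and so a negative cycle if there is one.

If there is none, the given matching is optimal. Part~(ii) then gives a lightest
$J$ for each $T=\{s,t\}$. Any path from $s$ to $t$ inside $J$ is a shortest one,
because the rest of $J$ has nonnegative weight.
\end{proof}

\begin{cor}
For nonnegative binary weights, a shortest path with an odd number of edges between
two given vertices can be found in $\AC^1$. The same holds for even paths.
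\end{cor}

\begin{proof}
We use Edmonds's reduction, as given in~\cite{GP81}. Take $G$ and a copy
$\bar G$, and match each $v$ to $\bar v$ by an edge of weight $0$. This matching is
optimal. A perfect matching of the graph without $\bar s$ and $\bar t$ differs from
it by cycles of nonnegative cost and by one path. The non-matching edges of that
path lie alternately in $G$ and $\bar G$, and they project to an odd path from $s$
to $t$ of the same weight. Every odd path arises in this way. Apply
Theorem~\ref{thm:main}\,(ii). For even paths, delete $\bar s$ and $t$ instead.
\end{proof}

\subsection{Integer programs of Edmonds--Johnson type}

\begin{cor}
Consider the program
\[
 \min\{c^{\mathsf T}x: Ax=b,\ l\le x\le u,\ x\text{ integral}\},
\]
where all data are integers in binary and $\sum_i|A_{ij}|\le2$ for every column
$j$. Given a feasible $x$, one can decide in $\AC^1$ whether it is optimal, and
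find a better feasible solution if it is not.
\end{cor}

\begin{proof}
For $K\ge1$ we build a graph $G_K$. For each $j$, create $\min(K,u_j-x_j)$
\emph{steps} of type $(j,+)$ and $\min(K,x_j-l_j)$ steps of type $(j,-)$. A step of
type $(j,\varepsilon)$ is a matching edge of weight $-\varepsilon c_j$. Label its
two endpoints by the nonzero entries of the column $\varepsilon A_j$, a label
being a row together with a sign. An entry $\pm2$ labels both endpoints. Endpoints
left without a label are \emph{free}. Add a non-matching edge of weight $0$
between any two endpoints that have the same row and opposite signs, or that are
both free. The two endpoints may belong to the same step.

Given a perfect matching of $G_K$, let $g$ be the signed sum of the unit vectors of
the steps that it omits. Then $Ag=0$, the point $x+g$ is feasible, and the weight
of the matching exceeds that of the given one by $c^{\mathsf T}g$. Conversely,
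every feasible $x+g$ arises in this way for large $K$. Indeed, in each row the
labels of the two signs are equally many, and the number of free endpoints is then
even. So $x$ is not optimal if and only if some $G_K$ has an alternating cycle of
negative cost.

Take such a cycle with the fewest edges, and orient it. If it used three steps of
the same type, two of them would be traversed in the same direction. Exchanging
the successors of these two would split the cycle into two shorter alternating
cycles, one of them negative. So the cycle uses at most two steps of each type,
and a copy of it lies in $G_2$. This graph has polynomial size, and we apply
Theorem~\ref{thm:main}\,(i) to it.
\end{proof}

\section{Back to proof nets}\label{sec:nets}

We use the following results of~\cite{Ngu20}, to which we refer for the logical
definitions.
\begin{enumerate}
\item[(N1)] The \emph{graphification} of a proof structure is a graph with a
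perfect matching, computable in $\AC^0$. The structure is an MLL+Mix proof net if
and only if this matching is unique~\cite[\S5.1]{Ngu20}.
\item[(N2)] Its sequent calculus proofs correspond, rule by rule, to the
\emph{derivations} of its graphification~\cite[\S5.1]{Ngu20}. A derivation builds
a matched graph by two operations. The first is disjoint union. The second takes
two disjoint graphs and adds a matching edge $ab$, joining $a$ to vertices of one
graph and $b$ to vertices of the other. Each of $a,b$ must get a neighbor unless
its graph is empty.
\item[(N3)] The \emph{kingdom ordering} of a proof net is the transitive closure of
its predecessor and dependency relations~\cite{Bel97}. Each dependency query
reduces in $\AC^0$ to a correctness test, or to the existence of a perfect matching
in a graph given with a matching that misses four
vertices~\cite[\S6.1 and Appendix~A]{Ngu20}.
\end{enumerate}

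\subsection{Correctness and the kingdom ordering}

By Theorem~\ref{thm:main}\,(i) and (N1), \textsc{UniquenessPM} and
\textsc{MixCorr} are in $\AC^1$. Deciding whether a graph has a unique perfect
matching, when none is given, reduces to \textsc{UniquenessPM} in $\NC^2$ by an
algorithm of Rabin and Vazirani~\cite{RV89} (see~\cite[\S4.2]{Ngu20}). That
problem is therefore in $\NC^2$, as Lovász's conjecture predicts.

The kingdom ordering is also computable in $\AC^1$. For a query of the second kind
in (N3), attach a pendant vertex to each of the four unmatched vertices, and extend
the matching by the four pendant edges. Then apply Corollary~\ref{cor:update}\,(d)
with zero weights, taking for $F$ the pendant vertices.

\subsection{Sequentialization by sorting}

The kingdom ordering does not determine a sequentialization, because in the
presence of Mix a maximal link may be unable to come last~\cite[\S6]{Ngu20}. The
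weighted theory does. Suppose that $M$ is the unique perfect matching of $G$. Give
weight $0$ to its edges and $-1$ to all other edges. Then $M$ is optimal, and the
function $\varphi$ of Section~\ref{sec:dual} is defined. Here $-\varphi(v)$ is the
largest number of non-matching edges on an alternating path that starts at $v$ and
whose first and last edges are in $M$.

\begin{prop}\label{prop:sort}
List the edges of $M$ as $f_1,\dots,f_k$, in nonincreasing order of the larger
value of $\varphi$ at their endpoints. Then each $f_i$ is a bridge of the subgraph
$G_i$ induced by $V(\{f_i,\dots,f_k\})$.
\end{prop}

\begin{proof}
Write $f=f_i=ab$, where $b$ maximizes $\varphi$ over $G_i$. Let $A$ be the largest
member of $\cL^+\cup\{\{a\}\}$ that contains $a$ but not $b$. By
Proposition~\ref{prop:dual}\,(c), we have $r\notin A$, and $f$ is the only edge of
$M$ in $\delta(A)$.

We first show that $\varphi(v)\le\varphi(a)$ for all $v\in A$. We may assume that
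$A\in\cL^+$. By Proposition~\ref{prop:dual}\,(b), an optimal perfect matching of
$G^+-a$ contains a perfect matching of $G[A]-a$. By uniqueness, the latter is a
part of $M$, so it has weight $0$. Replace it by a perfect matching of $G[A]-v$,
which exists by the same item and has weight at most $0$. The result is a perfect
matching of $G^+-v$ of weight at most $\varphi(a)$.

Now suppose that $e=uv\ne f$ is an edge of $G_i$ with $v\in A$ and $u\notin A$.
Then $e\notin M$, and
\[
 t(e)=-1+\varphi(u)+\varphi(v)<\varphi(b)+\varphi(a)=t(f).
\]
On the other hand, $L_e$ strictly contains $A$, so it contains $b$ by the
maximality of $A$. Hence $L_f\subseteq L_e$, and Proposition~\ref{prop:dual}\,(a)
gives $t(e)\ge\tau(L_e)\ge\tau(L_f)=t(f)$. This is a contradiction. So $f$ is the
only edge of $G_i$ in $\delta(A)$.
\end{proof}

\begin{thm}
A sequent calculus proof of an MLL+Mix proof net can be computed in $\AC^1$.
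\end{thm}

\begin{proof}
Sort the matching edges of the graphification as in Proposition~\ref{prop:sort}.
Let $K_i$ be the component of $G_i$ that contains $f_i=ab$. Since $f_i$ is a
bridge, each component of $K_i-a-b$ is adjacent to exactly one of $a$ and $b$.
Such a component equals $K_j$, where $f_j$ is its first edge in the list. So $K_i$
is obtained by forming the disjoint union of the components on each side and then
adding $f_i$. Likewise, the whole graph is a disjoint union of some of the $K_j$.
All of this is read off from connectivity queries, made in parallel. We obtain a
derivation, which (N2) translates into a proof.
\end{proof}

\section{Conclusion}

Once a perfect matching is given, the basic questions about its alternating paths
and cycles can be answered in general graphs within the depth that repeated
squaring achieves for directed graphs, whatever the size of the weights. Blossoms
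can be nested to linear depth. Along one optimal cycle, however, they interact
only through an outerplanar graph, and that graph has small balanced separators.

\subsection{Open questions}

The main question is still whether a perfect matching of a general graph can be
found in $\NC$. Our argument needs a dual solution that is optimal both for the
given matching and for the one sought. It therefore performs one augmentation at a
time, whereas an $\NC$ algorithm along these lines would have to perform many at
once.

We also leave open whether \textsc{MixCorr} is in $\NL$, as correctness is without
Mix~\cite{JM11}. Our table has to store whole fragments in order to test their
disjointness, so it gives no such bound. Finally, it would be useful to reduce the
size of our circuits to that of $(\min,+)$ matrix multiplication, and to extend
Lemma~\ref{lem:pieces} to weighted linear matroid parity.

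\end{document}
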